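\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\ZZ{{\mathbb Z}}
\newcommand\RR{{\mathbb R}}
\newcommand\EE{{\mathbb E}}
\newcommand\tO{\widetilde O}
\newcommand\om{\omega}
\newcommand\la{\lambda}
\newcommand\ka{\kappa}

\title[The Toda lattice on $\ZZ$ is Bernoulli]{Darboux transformations and the Bernoulli property of the Toda lattice on the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Toda lattice on the integers in thermal equilibrium is a Bernoulli flow, at every temperature and pressure. The Lax operator is a doubly infinite random Jacobi matrix. A soliton that goes past the origin acts on it by a Darboux transformation, whose free parameter is the position of the soliton. The obstacle is the presence of arbitrarily slow solitons, which can cross the origin both in the past and in the future. We reproduce their effect by other Darboux transformations, with parameters chosen at random so that the law of the spectral data hardly changes. It follows that two consecutive time intervals of length $n$ are independent up to an error $O(n^{-\gamma})$ in Ornstein's distance.
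\end{abstract}

\maketitle

\section{Introduction}

Our aim is to prove that the Toda lattice on $\ZZ$, started from thermal equilibrium, is a Bernoulli flow. In terms of the momenta $b_k$ and of $a_k=e^{(q_k-q_{k+1})/2}$, where $q_k$ are the positions, the equations of motion are
\begin{equation}\label{toda}
\dot a_k=\tfrac12a_k(b_k-b_{k+1}),\qquad \dot b_k=a_{k-1}^2-a_k^2,\qquad k\in\ZZ.
\end{equation}
In \emph{thermal equilibrium} with parameters $\beta,\theta>0$ all these variables are independent, $b_k$ is a centered Gaussian of variance $1/\beta$, and $a_k^2$ has the gamma law of shape $\theta$ and rate $\beta$. The equations can be solved for almost every initial condition, and they define a flow $T_t$ that preserves this measure (see \cite{LLL} and \cite[Propositions 2.5 and 4.7]{Ag1}). We show that each $T_t$, $t\neq0$, is isomorphic to a Bernoulli shift. This is the top of the usual hierarchy of ergodic properties, strictly above mixing and the Kolmogorov property.

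Which infinite Hamiltonian systems are Bernoulli is a question from the 1970s. The answer is positive for the ideal gas and for a large class of harmonic crystals \cite{LL}. For hard rods, Sinai \cite{Si} obtained the Kolmogorov property, and Aizenman, Goldstein and Lebowitz \cite{AGL} proved the Bernoulli property when the effective velocities stay away from zero. That hypothesis excludes thermal equilibrium. For nonlinear wave equations there is McKean's proof of ergodicity for the sinh-Gordon equation \cite{McK}, and the recent proof \cite{KdV} of mixing for KdV with white noise data, conjectured in \cite{KMV}. For the Toda lattice, Aggarwal \cite{Ag1,Ag2} and Aggarwal and Nicoletti \cite{AN1} have described, for small $\theta$, the trajectories of the solitons and the fluctuations of the currents; see also \cite{AN2} for the hydrodynamic limit. These works concern large-scale limits. We know of no earlier proof of the Bernoulli property for an anharmonic chain.

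We start in Section \ref{sec2} with a description that resembles a result of de la Iglesia and Juarez \cite{dIJ}. They show that the Darboux transformations of a doubly infinite stochastic Jacobi matrix come in families with one free parameter, and that the effect on the spectral matrix is a rational factor together with an atom whose mass depends on the parameter. We work with the Lax matrix $L$, with diagonal $(b_k)$ and off-diagonal $(a_k)$. Every eigenvalue $\la_p$ can be viewed as such an atom, and its free parameter $u_p$ as the position of a soliton. Once the soliton has crossed the origin, all that remains of it there is the factor $|\la-\la_p|^{\pm2}$ in the spectral measure. Logarithms of these factors are the phase shifts in the scattering relation of \cite{Ag1}.

In Section \ref{sec3} we show that the points $(\la_p,u_p)$ form a Poisson process, apart from a few exceptional ones. This rests on the fact that the spectral measure of a half-line in thermal equilibrium is a Dirichlet process (see \cite{DE,DS,NTT}).

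Section \ref{sec4} contains the main results. Fast solitons cross the origin either in the past or in the future, and these two groups are independent. Slow solitons wander around the origin, and each crossing changes all the later phases. This is the situation left out of \cite{AGL}. It resembles a random walk in a random scenery, which need not be Bernoulli \cite{Ka}. Our solution is to delete the slow solitons and to imitate their crossings by inserting new, faster solitons with almost the same eigenvalue. The free parameters of the new solitons can be spread over a long interval, so the insertions are almost invisible in the Poisson process. If $Q_n$ is the law of finitely many discretized observables during a time $n$, we obtain
$$
\bar d\,(Q_{2n},Q_n\otimes Q_n)\leq Cn^{-\gamma}
$$
(Theorem \ref{thmblock}). The Bernoulli property then follows from a criterion of Shields (Theorem \ref{thmmain}). Finally, Section \ref{sec5} applies the results to two observables.

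By scaling we take $\beta=1$. Throughout, $\theta>0$ and an integer $R\geq1$ are fixed and $n$ is large. We write $A\lesssim B$, or $A=\tO(B)$, if $|A|\leq(\log n)^CB$ for a constant $C$. An event holds \emph{with high probability} if it fails with probability $O(n^{-\gamma})$ for some $\gamma>0$. Constants may depend on $\theta$ and $R$.

\section{Darboux transformations of finite Jacobi matrices}\label{sec2}

Consider a finite Jacobi matrix with sites $-N_-\leq k\leq N_+$, and let $\sum_p\mu_p\delta_{\la_p}$ be a positive multiple of its spectral measure at the site $N_+$. Under \eqref{toda} with free ends, the eigenvalues are constant and the masses become $\mu_pe^{t\la_p}$ (see \cite{Mo}). By Heine's formula, the Hankel determinant of order $k$ of this measure is
\begin{equation}\label{heine}
\tau_k(t)=\sum_{|B|=k}\ \prod_{p\in B}\mu_pe^{t\la_p}\prod_{\{p,q\}\subset B}(\la_p-\la_q)^2 .
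\end{equation}
The quotient $\tau_k'/\tau_k$ is the sum of the last $k$ diagonal entries. Therefore \eqref{toda} gives
\begin{equation}\label{atau}
a_j(t)^2=(\log\tau_{N_+-j})''(t).
\end{equation}

A Darboux transformation at $\la$ factors the matrix minus $\la$ into two bidiagonal matrices and exchanges them. Depending on the order of the factors, it multiplies the measure by $x-\la$ (Christoffel), or divides it by $x-\la$ and adds a free mass at $\la$ (Geronimus); see \cite{Ze}, and \cite{dIJ} for the whole line. One step of each kind adds an atom and keeps the other ones. This is the double commutation of \cite{GT}. Each mass $\mu_p$ is thus the free parameter of a Darboux transformation. We now rewrite these parameters in a way that treats both sides of the origin alike.

A \emph{configuration} $X$ is a finite set of points $p=(\la_p,u_p)\in\RR^2$ with distinct $\la_p$, together with a reference subset $B_0\subset X$. For $B\subset X$ put $\om_p(B)=\mathbf 1_B(p)-\mathbf 1_{B_0}(p)$ and
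\begin{equation}\label{weight}
W_t(B)=\exp\Big(\sum_p\om_p(t\la_p-u_p)\Big)\prod_{\{p,q\}\subset X}|\la_p-\la_q|^{2\om_p\om_q}.
\end{equation}
One may think of $B$ as the set of solitons to the right of the origin, and of $\om_p\neq0$ as saying that $p$ has crossed it. Let $P^X_{t,j}$ be the probability proportional to $W_t$ on the subsets of size $|B_0|-j$. A \emph{ground state} is a subset of that size with maximal weight. Let $V_j(X,t)$ be the variance of $\sum_{p\in B}\la_p$ under $P^X_{t,j}$, or $0$ if there is no such subset. If we set
\begin{equation}\label{mass}
\mu_p=e^{-u_p}\prod_{q\in B_0\setminus\{p\}}(\la_p-\la_q)^{-2},
\end{equation}
then $W_t(B)$ is proportional to the term of $B$ in \eqref{heine}. So when $|B_0|=N_+$, formula \eqref{atau} reads $a_j(t)^2=V_j(X,t)$.

Suppose that $X=Z\cup Y$ and that we condition $P^X_{t,j}$ on the values $\om_p$, $p\in Y$. By \eqref{weight} we get the measure $P^Z_{t,j'}$, with $j'=j+\sum_{p\in Y}\om_p$, except that the mass of each point $(\la,u)$ of $Z$ is multiplied by
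\begin{equation}\label{darboux}
\prod_{p\in Y}|\la-\la_p|^{2\om_p}.
\end{equation}
This is a product of double Christoffel and double Geronimus factors, and it does not involve the free parameters $u_p$, $p\in Y$. The next lemma controls the effect of such a factor.

\begin{lemma}\label{lemodds}
If every mass $\mu_q$ is multiplied by $e^{g(\la_q)}$, where $|g(\la_q)|\leq D$, then the odds of each event $\{p\in B\}$ change by a factor between $e^{-2D}$ and $e^{2D}$.
\end{lemma}
\begin{proof}
Absorb $e^{t\la_q}$ into $\mu_q$ and let $k=|B|$. By Heine's formula the odds are $\mu_pK(\la_p,\la_p)$, where $K$ is the Christoffel--Darboux kernel of order $k$ of the other atoms. The claim follows from
$$
K(\la_p,\la_p)^{-1}=\min\Big\{\sum_{q\neq p}\mu_q\,f(\la_q)^2:\ \deg f<k,\ f(\la_p)=1\Big\}.\qedhere
$$
\end{proof}

We also need to locate the likely sets $B$. Let $\Lambda=[-\log n,\log n]$. We call $X$ \emph{admissible} if it has at most $n^5$ points, all $\la_p$ lie in $\Lambda$, and $|\la_p-\la_q|\geq n^{-10}$ for $p\neq q$. With $\log_*x=\log\max(x,n^{-10})$, the \emph{field} of $B$ is
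$$
\Phi_{B,t}(\la)=t\la+2\sum_p\om_p(B)\log_*|\la-\la_p| .
$$
Let $|B'|=|B|$ and $\delta_p=\om_p(B')-\om_p(B)$. Expanding \eqref{weight}, we get for admissible $X$
\begin{equation}\label{ratio}
\frac{W_t(B')}{W_t(B)}=\exp\Big(\sum_{p\in B\triangle B'}\big[\delta_p(\Phi_{B,t}(\la_p)-u_p)+O(\log n)\big]\Big)\prod_{\{p,q\}}|\la_p-\la_q|^{2\delta_p\delta_q}.
\end{equation}
Since $\sum\delta_p=0$, we may add a constant to $\Phi_{B,t}$ here. For the same reason the last product is the square of a Cauchy determinant, so it is at most $n^{C|B\triangle B'|}$ by Hadamard's inequality.

Given a function $F$ on $\Lambda$, we say that $B$ \emph{follows $F$ up to $r$} if $B$ contains every $p$ with $u_p<F(\la_p)-r$ and no $p$ with $u_p>F(\la_p)+r$.

\begin{lemma}\label{lemstab}
Let $X$ be admissible, $E\geq\log^2n$ and $|B^*|=|B_0|-j$. Assume that
\begin{itemize}
\item[(i)] $B^*$ follows $F$ up to $E$;
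\item[(ii)] $|\Phi_{B^*,t}+\chi-F|\leq E$ on $\Lambda$, for some constant $\chi$;
\item[(iii)] there are $\tO(E)$ points with $|u_p-F(\la_p)|\leq6E$.
\end{itemize}
Then every ground state $B$ of $P^X_{t,j}$ satisfies $|B\triangle B^*|\lesssim E$ and follows $F$ up to $\tO(E)$. The same is true for a random $B$ with probability at least $1-e^{-E}$.
\end{lemma}
\begin{proof}
Let $d_p=|u_p-F(\la_p)|$. For $p\in B\triangle B^*$, (i) gives $\delta_p(F(\la_p)-u_p)\leq2E-d_p$. By \eqref{ratio} and (ii), $W_t(B)/W_t(B^*)\leq\prod_{p\in B\triangle B^*}e^{4E-d_p}$. Hence, by (iii),
$$
\sum_Be^{E|B\triangle B^*|}\frac{W_t(B)}{W_t(B^*)}\leq\prod_p\big(1+e^{5E-d_p}\big)\leq e^{\tO(E^2)} .
$$
So there is $k\lesssim E$ such that $|B\triangle B^*|\leq k$ for every ground state, and for a random $B$ with probability at least $1-e^{-2E}$.

Take such a $B$, and suppose that it contains a point $p$ with $u_p>F(\la_p)+r$, where $r\geq E$. Then $p\notin B^*$, so there is $q\in B^*\setminus B$, and $u_q\leq F(\la_q)+E$. The fields of $B$ and $B^*$ differ by $O(k\log n)$. By \eqref{ratio}, replacing $p$ with $q$ multiplies the weight by at least $e^{r-O(E+k\log n)}$, which exceeds $e^{3E}$ for a suitable $r\lesssim E$. This is impossible for a ground state. For a random $B$ it has probability at most $n^{10}e^{-3E}$, because the replacement is at most $n^{10}$-to-one. A missing point with $u_p<F(\la_p)-r$ is treated in the same way.
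\end{proof}

\section{The spectral measures in thermal equilibrium}\label{sec3}

Let $f(\la)=\int_0^\infty y^{\theta-1}e^{i\la y-y^2/2}\,dy$, and let $\rho$ be the probability density proportional to $e^{-\la^2/2}|f(\la)|^{-2}$. We will use the following known facts. Consider the $N\times N$ Jacobi matrix with independent entries, where $b_k$ is standard Gaussian and $a_k^2$ is gamma of shape $\theta(1-k/N)$ and rate $1$. The weights of its spectral measure at the first site have the Dirichlet law with all parameters $\theta/N$, and they are independent of the eigenvalues \cite{DE}. As $N\to\infty$ the empirical measure of the eigenvalues converges in probability to $\rho$, and
$$
\log\rho(\la)=-\frac{\la^2}2+2\theta\int\log|\la-y|\,\rho(y)\,dy+\mathrm{const}
$$
(see \cite{ABG,DS,Sp,GM}). Put $v=-\rho'/\rho$. Differentiating, we obtain
\begin{equation}\label{veq}
v(\la)=\la+2\theta\int\log|\la-y|\,v(y)\rho(y)\,dy,\qquad\int v\rho=0 .
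\end{equation}
This is the equation for the effective velocity of the solitons (compare \cite{Ag2}), measured in the coordinate $u$. It is important for us that $v$ has just one zero, and that this zero is simple.

\begin{lemma}\label{lemv}
The function $\rho$ is even, and there are $c,C>0$ such that $ce^{-\la^2/2}\leq\rho(\la)\leq Ce^{-\la^2/4}$ and $c\leq v(\la)/\la\leq1$.
\end{lemma}
\begin{proof}
Integration by parts gives $f''+\la f'+\theta f=0$, so $y=e^{\la^2/4}f$ solves $y''=(\la^2/4+1/2-\theta)y$. Hence $S=|y|^2$, which is a multiple of $1/\rho$, solves $S'''=(\la^2+2-4\theta)S'+\la S$. Another integration by parts shows that
$$
\widetilde S(\la)=\int_0^1e^{s\la^2/2}s^{-1/2}(1-s)^{\theta-1}(1+s)^{-\theta}\,ds
$$
solves the same equation. Let $w$ have density proportional to $w^{\theta-1}(1-w^2)^{-1/2}$ on $(0,1)$. Writing $|f|^2$ as a double integral in polar coordinates, and substituting $s=(1-w)/(1+w)$ in $\widetilde S$, we find
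$$
\frac{S''(0)}{S(0)}=1-2\theta\,\EE(1-w),\qquad\frac{\widetilde S''(0)}{\widetilde S(0)}=1-\EE\frac{2w}{1+w}.
$$
These numbers are equal, because the derivative of $w^\theta\sqrt{(1-w)/(1+w)}$ has integral zero. Both functions are even, so $S$ is a multiple of $\widetilde S$. This gives the bounds on $\rho$. Moreover $v(\la)/\la$ is the mean of $s$ for the normalized integrand of $\widetilde S(\la)$. This mean lies in $(0,1)$ and increases with $\la^2$.
\end{proof}

Now let $L$ be the Lax matrix on $\ZZ$ in thermal equilibrium. Let $m_+$ be $a_0^2$ times the spectral measure at the site $1$ of the restriction of $L$ to $k\geq1$. Let $m_-$ be $a_{-1}^2$ times the spectral measure at $-1$ of the restriction to $k\leq-1$. Clearly $m_+$, $m_-$ and $b_0$ are independent. The following description is known (see \cite{NTT}), and we recall the argument.

\begin{lemma}\label{lemgamma}
Each of $m_\pm$ has the form $\sum w\,\delta_x$, where the pairs $(x,w)$ form a Poisson process with intensity $\theta\rho(x)\,dx\,e^{-w}dw/w$.
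\end{lemma}
\begin{proof}
Given its eigenvalues, the spectral measure of the $N\times N$ matrix above is a Dirichlet process whose base is $\theta$ times the empirical measure. So it converges in law to the Dirichlet process with base $\theta\rho$. The entries converge in law to those of a half-line in thermal equilibrium, which is essentially self-adjoint by Carleman's criterion. Hence the limit is the spectral measure of that half-line. Multiplying it by an independent gamma variable of shape $\theta$ gives the stated gamma process.
\end{proof}

From now on we fix
$$
\ka=\tfrac1{100},\qquad\eta=n^{-12\ka},\qquad\mathcal R=\{(\la,u):\la\in\Lambda,\ \log^6n\leq|u|\leq n^3\}.
$$

\begin{proposition}\label{proprep}
The Toda lattice in thermal equilibrium can be coupled with a random configuration $X=X_0\cup X_1$, where $X_1$ is a Poisson process on $\mathcal R$ with intensity $\theta\rho(\la)\,d\la\,du$, independent of $X_0$, so that with high probability:
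\begin{itemize}
\item[(a)] $X$ is admissible;
\item[(b)] each point of $X_0$ is either \emph{remote}, meaning $|u|>n^3$, or \emph{central}, meaning $|u|\lesssim1$ and $2\eta\leq|\la|\leq\sqrt{\ka\log n}$, and there are $\tO(1)$ central points;
\item[(c)] a point that is not central belongs to $B_0$ if and only if $u<0$;
\item[(d)] $|a_j(t)^2-V_j(X,t)|\leq1/n$ for all $|j|\leq R$ and $|t|\leq n$.
\end{itemize}
\end{proposition}
\begin{proof}
All the estimates below hold with high probability.

\emph{Step 1: truncation.} Discard the atoms of $m_\pm$ with $w<e^{-n^4}$. The numbers $N_\pm$ of remaining atoms are of order $n^4$. Together with $b_0$, these atoms define a finite Jacobi matrix $\widehat L$ with sites $-N_-\leq k\leq N_+$, and $\|\widehat L\|\leq2\log n$.

For $|k|\leq n^2+2$ we have $n^{-C}\leq a_k\leq n$ and $|b_k|\leq n$. So the orthonormal polynomials of $m_\pm$ satisfy $|f_k(x)|\leq(n^C(1+|x|))^{k+1}$ for $k\leq n^2+1$. The integral of $(1+|x|)^{3n^2}$ over the discarded atoms has expectation at most $e^{-n^4}n^{Cn^2}$. Hence the truncation changes the integrals of $f_kf_l$ and $xf_kf_l$ by at most $e^{-n^4/2}$. By Gram--Schmidt, the entries of $L$ and $\widehat L$ with $|k|\leq n^2$ differ by at most $e^{-n^4/3}$.

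Let both matrices evolve. By stationarity and \eqref{toda}, $\sup_{0\leq t\leq1}(a_k(t)+|b_k(t)|)$ has all moments. So the entries of $L(t)$ are at most $\sqrt n$ for $|k|\leq n^2$ and $|t|\leq n$. If $e_i(t)$ is the largest difference between the two solutions at the sites $|k|\leq i<n^2$, then $e_i(t)\leq e_i(0)+C\sqrt n\,|\int_0^te_{i+1}|$. Iterating $J=\lfloor n^2\rfloor-R$ times gives
$$
e_R(t)\leq e^{-n^4/3+Cn^{3/2}}+C\sqrt n\,(Cn^{3/2})^J/J!\leq e^{-n},\qquad|t|\leq n .
$$
It is therefore enough to prove (d) for $\widehat L$, with a smaller error.

\emph{Step 2: separation.} Let $\varepsilon=e^{-\log^2n}$. Call a remaining atom \emph{near} if $w\geq\varepsilon$ and \emph{far} otherwise. There are at most $\log^3n$ near atoms. Summing over the atoms of both sides, put
$$
D(z)=z-b_0-\sum\frac w{z-x},\qquad D_0(z)=z-b_0-\sum_{\text{near}}\frac w{z-x}.
$$
The zeros of $D$ are the eigenvalues of $\widehat L$. The function $1/D_0$ is the Stieltjes transform of a probability measure carried by the zeros $\zeta$ of $D_0$, which interlace with the near atoms.

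All the positions $x$ lie in $\Lambda$ and are $n^{-10}$ apart. By independence, the far ones are also $n^{-10}$ away from the zeros $\zeta$. The zeros are $n^{-10}$ apart as well. Indeed, two closer zeros would enclose a near atom $(x,w)$, and then $D_0(z)+w/(z-x)$ would vanish within $n^{-10}$ of $x$; but this function is independent of $x$.

We have $|\zeta|\leq\max(|b_0|,\max_{\text{near}}|x|)+(\sum w)^{1/2}\leq\sqrt{\ka\log n}$. There is no near atom in $[-\eta^{1/3},\eta^{1/3}]$, so $D_0'\lesssim\eta^{-2/3}$ on $[-2\eta,2\eta]$. A zero in this interval would confine $b_0$ to an interval of length $\tO(\eta^{1/3})$. Thus $|\zeta|\geq2\eta$. Finally $|\zeta-x|\geq\varepsilon n^{-C}$ for each near atom, since the other terms of $D_0(\zeta)=0$ are $O(n^C)$ when $x$ is the closest one.

\emph{Step 3: the spectral measure of $\widehat L$.} Let $\chi_+(z)=\prod(z-x)$, the product running over the $N_+$ atoms on the right. A normalized eigenvector with eigenvalue $\la$ has $\psi(0)^2=1/D'(\la)$, and $\psi(N_+)$ is a constant times $\psi(0)/\chi_+(\la)$. So the masses in Section \ref{sec2} can be taken as $1/(D'(\la)\chi_+(\la)^2)$. Write $\approx$ for equality up to a relative error $O(n^C\varepsilon^{1/3})$.

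At a far atom we have $n^{-10}\leq|D_0(x)|\leq n^C$. For $|z-x|\leq\varepsilon^{1/2}$ we have $D(z)+w/(z-x)\approx D_0(x)$, and the left side has derivative $O(n^C)$. So $D$ has a zero $\la$ with
$$
\la-x\approx w/D_0(x),\qquad D'(\la)\approx D_0(x)^2/w .
$$
Next let $\zeta$ be a zero of $D_0$, and let $d$ be the minimum of $1$ and its distance to the near atoms. Then $D_0'(\zeta)\geq\varepsilon^{1/2}/d$. For $|z-\zeta|\leq\varepsilon^{1/3}d$ we have $D_0'(z)\approx D_0'(\zeta)$, while $D-D_0$ and its derivative are $O(n^C\varepsilon)$. So $D$ has a zero $\la$ in this interval, with $D'(\la)\approx D_0'(\zeta)$ and $\chi_+(\la)\approx\chi_+(\zeta)$. By counting, we have found all the zeros of $D$.

We replace each eigenvalue by the corresponding $x$ or $\zeta$, and its mass by
\begin{equation}\label{masses}
\frac w{D_0(x)^2\chi_+(x)^2},\qquad\frac1{w\,\chi_+'(x)^2},\qquad\frac1{D_0'(\zeta)\chi_+(\zeta)^2},
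\end{equation}
for a far atom on the left, a far atom on the right and a zero of $D_0$, respectively. For $|t|\leq n$, each term of \eqref{heine} changes by a relative error $O(n^C\varepsilon^{1/3})$. So the variances in \eqref{atau} change by $o(1/n)$.

\emph{Step 4: the configuration.} Let $B_0$ consist of the far atoms on the right and of the smallest zeros $\zeta$, as many as there are near atoms on the right. Then $|B_0|=N_+$. Define $u_p$ from the masses \eqref{masses} by \eqref{mass}. This gives a configuration that satisfies (a) and (d). Put
$$
H(\la)=2\sum_{\text{near, right}}\log|\la-x|-2\sum_{\zeta\in B_0}\log|\la-\zeta| .
$$
The far atoms on the left and on the right have, respectively,
$$
u=-\log w+H(x)+2\log|D_0(x)|,\qquad u=\log w+H(x).
$$
The zeros $\zeta$ have $|u|\lesssim1$, by Step 2.

Condition on $b_0$ and on the near atoms. For $x\in\Lambda$ outside a set of measure $\tO(n^{-10})$, these formulas translate $\mp\log w$ by a known amount of size $O(\log^5n)$. Translations preserve $dw/w$, and $e^{-w}=1-O(\varepsilon)$ for far atoms. By Lemma \ref{lemgamma}, the points that fall in $\mathcal R$ are independent of the others, and their law is within $O(1/n)$ in total variation of the stated Poisson law. We couple them with $X_1$ and let $X_0$ be the rest. The far atoms with $|u|<\log^6n$ are $\tO(1)$ in number and have $\log(1/w)\lesssim1$, so their positions obey the bounds in (b). This proves (b) and (c).
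\end{proof}

\section{Compensating Darboux transformations and the Bernoulli property}\label{sec4}

We now study the configuration $X$ of Proposition \ref{proprep}. There are two levels of randomness: that of $X$, and that of $B$ given $X$. For the second one, we say that a property holds \emph{for all likely $B$} if it holds for every ground state and has probability at least $1-e^{-n^{1/4}}$.

\subsection{The positions of the solitons}

For a function $H$ and an interval $J\subset\Lambda$, let $N_H(J)$ be the number of points of $X$ with $\la_p\in J$ and $u_p<H(\la_p)$. We call $X$ \emph{regular} if it satisfies (a)--(c) and if, for all $J$ and all $H_i=t_iv+c_i$ with $|t_i|\leq n$ and $|c_i|\leq n^2$,
\begin{equation}\label{reg}
N_{H_2}(J)-N_{H_1}(J)=\theta\int_J(H_2-H_1)\rho+\tO\Big(1+\sqrt{|J|\,(|t_2-t_1|+|c_2-c_1|)}\Big).
\end{equation}
This holds with high probability. To see it, apply the Chernoff bound for Poisson variables with the parameters in a grid of mesh $n^{-10}$, and pass to other values by monotonicity in $J$ and $c_i$. Deleting one point only changes the constants.

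The function $y\mapsto\log_*|\la-y|$ has size and total variation $O(\log n)$ on $\Lambda$. So, for a signed measure $\nu$ on $\Lambda$,
\begin{equation}\label{disc}
\int\log_*|\la-y|\,d\nu(y)\lesssim\sup_J|\nu(J)| .
\end{equation}
By Lemma \ref{lemv}, replacing $\log$ by $\log_*$ and $\RR$ by $\Lambda$ in \eqref{veq} produces errors $O(1/n)$, which we ignore from now on.

\begin{lemma}\label{lemlln}
Let $X$ be regular, $|t|\leq n$ and $|j|\leq R$. Then all likely $B$ for $P^X_{t,j}$ follow $tv$ up to $\tO(\sqrt n)$ and satisfy $\Phi_{B,t}=tv+\tO(\sqrt n)$ on $\Lambda$.
\end{lemma}
\begin{proof}
Let $B^*=\{p:u_p<tv(\la_p)+c\}$. We choose $c$, and break ties, so that $|B^*|=|B_0|-j$. By \eqref{reg} and $\int v\rho=0$ we can take $c\lesssim\sqrt n$. Again by \eqref{reg}, the measure $\sum_p\om_p(B^*)\delta_{\la_p}$ differs from $\theta tv\rho$ by $\tO(\sqrt n)$ on every interval. Then \eqref{disc} and \eqref{veq} give $\Phi_{B^*,t}=tv+\tO(\sqrt n)$. We conclude by Lemma \ref{lemstab} with $F=tv$ and $E=\tO(\sqrt n)$; its condition (iii) follows from \eqref{reg}.
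\end{proof}

Lemma \ref{lemlln} does not tell on which side a soliton with $|\la|\lesssim n^{-1/2}$ is. For this we need a better precision on shorter time intervals. Let
$$
M=n^{1-\ka},\qquad E_1=n^{1/2-\ka/4}.
$$

\begin{lemma}\label{leminc}
Let $X$ be regular, $p\in X_1$ and $|t|\leq n$. There is a function $F$, depending only on $t$ and on $X\setminus\{p\}$, with the following property. If $|t'|\leq n$, $|t'-t|\leq M$ and $|j|\leq R$, then all likely $B$ for $P^X_{t',j}$ follow $F+(t'-t)v$ up to $\tO(E_1)$.
\end{lemma}
\begin{proof}
Let $G$ be a ground state of $P^{X\setminus\{p\}}_{t,0}$, selected by a fixed rule. Put $F=\Phi_{G,t}+\chi$, where $\chi$ is such that $\max_{q\notin G}(F(\la_q)-u_q)=0$ in $X\setminus\{p\}$. No exchange of two points increases the weight of $G$. So by \eqref{ratio}, $G$ follows $F$ up to $O(\log n)$. Since $|G|$ is prescribed, Lemma \ref{lemlln} and \eqref{reg} show that $h=F-tv$ is $\tO(\sqrt n)$.

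We first bound the oscillation of $h$. Let $\nu=\sum_q\om_q(G)\delta_{\la_q}-\theta tv\rho$. By Lemma \ref{lemlln} and \eqref{reg}, $\nu(J)\lesssim1+\sqrt{n|J|}$ for every interval $J$. Let $\delta=n^{-\ka/2}$ and $|\la-\la'|\leq\delta$. By \eqref{veq},
$$
h(\la)-h(\la')=2\int\big(\log_*|\la-y|-\log_*|\la'-y|\big)\,d\nu(y)+O(1).
$$
The part $|y-\la|\leq2\delta$ contributes $\tO(\sqrt{n\delta})$. Where $|y-\la|$ is of order $2^k\delta$, the integrand has size and variation $O(2^{-k})$, and the contribution is $\tO(2^{-k}\sqrt{n2^k\delta})$. Hence $h(\la)-h(\la')\lesssim\sqrt{n\delta}=E_1$.

Cut $\Lambda$ into $\tO(1/\delta)$ cells of length at most $\delta$. On each cell $F$ lies between two functions $tv+\mathrm{const}$ that are $\tO(E_1)$ apart. Let $F'=F+(t'-t)v+c$ with $|c|\leq M$. Applying \eqref{reg} in each cell and adding, we get for every interval $J$
$$
N_{F'}(J)-N_F(J)=\theta\int_J\big((t'-t)v+c\big)\rho+\tO\big(E_1+\sqrt{M/\delta}\big),
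$$
and $\sqrt{M/\delta}=E_1$. In the same way, only $\tO(E_1)$ points lie within distance $\tO(E_1)$ of the graph of $F$ or of $F'$. Thus we can choose $c\lesssim E_1$ so that $B^*=\{q\in X:u_q<F'(\la_q)\}$ has size $|B_0|-j$, after breaking ties. By \eqref{disc} and \eqref{veq},
$$
\Phi_{B^*,t'}=\Phi_{G,t}+(t'-t)v+\tO(E_1).
$$
It remains to apply Lemma \ref{lemstab}.
\end{proof}

\subsection{The compensation}

Let
$$
\eta_0=n^{-1/2+\ka/10},\qquad\ell=n^{1-2\ka},\qquad t_0=n^{1-\ka/20},\qquad t_i=t_0+iM,
$$
where $i\geq0$ runs over the at most $n^\ka$ values with $t_i\leq n$. A point of $X_1$ is \emph{slow} if $|\la|<\eta_0$. The other points of $X_1$ form the set $Z^+$, where $\la u>0$, and the set $Z^-$, where $\la u<0$. Let $Y$ consist of $X_0$ and the slow points. Then $Y$, $Z^+$ and $Z^-$ are independent. The \emph{nominal time} of a point of $Z^+$ is $u/v(\la)$.

Assume that $X$ is regular and $t_0\leq t\leq n$. Note that $t_0\eta_0=n^{1/2+\ka/20}$ and $\ell\eta=n^{1-14\ka}$ are larger than $\sqrt n$ by a power of $n$. So Lemmas \ref{lemv} and \ref{lemlln} give the following, for all $|j|\leq R$ and all likely $B$.
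\begin{itemize}
\item[(P1)] The remote points and the points of $Z^-$ have $\om_p=0$.
\item[(P2)] A central point is in $B$ if and only if $\la_p>0$. So its $\om_p$ is determined by $X_0$, and it is either $0$ or the sign of $\la_p$.
\item[(P3)] A point of $Z^+$ with $|\la|\geq\eta$ and nominal time at least $t+\ell$ has $\om_p=0$.
\item[(P4)] Only $\tO(n^{\ka/5})$ slow points have $\om_p\neq0$, since such points satisfy $|u|\lesssim n\eta_0$.
\end{itemize}

Let $X^{(i)}$ consist of $Y$ and of the points of $Z^+$ with $|\la|<\eta$ or with nominal time less than $t_i+\ell$. Take a ground state of $P^{X^{(i)}}_{t_i,0}$, selected by a fixed rule, and let $k_i$ be the sum of its $\om_p$ over the slow points. If $|k_i|>n^{\ka/2}$, we reset $k_i$ to $0$. We also put $k_{-1}=0$. For regular $X$, by (P1) and (P3), this ground state extended by $\om_p=0$ is a ground state of $P^X_{t_i,0}$. By (P4) there is then no reset.

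We now insert new points, called \emph{proxies}. \emph{Zone $i$} is the region where $|\la|\geq\eta$ and $t_i+\ell\leq u/v(\la)\leq t_i+2\ell$. Each proxy is drawn independently from the intensity $\theta\rho\,d\la\,du$, restricted to a part of a zone and normalized.
\begin{itemize}
\item In zone $i$ we insert $|k_i-k_{i-1}|$ proxies with $\eta\leq|\la|\leq2\eta$ and with $\la$ of the same sign as $k_i-k_{i-1}$.
\item If $X_0$ satisfies (b), then for each central point with $\om_p\neq0$ in (P2) we insert in zone $0$ one proxy with $|\la-\la_p|\leq\eta$.
\end{itemize}
There are $O(n^{3\ka/2})$ proxies. Let $\widehat Z^+$ be the union of $Z^+$ and the proxies, with reference subset $\{u<0\}$. The conditional density of the coordinate $\la$ of a proxy is $\tO(1/\eta)$. Hence $X\cup\widehat Z^+$ is admissible with high probability.

\begin{lemma}\label{lemtv}
Given $Y$, the law of $\widehat Z^+$ is within $n^{-1/3}$ in total variation of the Poisson law of $Z^+$.
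\end{lemma}
\begin{proof}
Add to a Poisson process one point drawn from its normalized intensity on a region of mass $A$. The new law has density $N/A$ with respect to the old one, where $N$ counts the points in the region. So the distance between them is at most $A^{-1/2}$. By Lemma \ref{lemv}, every region we use has mass $A\geq c\,\ell\eta^2n^{-\ka}=cn^{1-27\ka}$.

Let $Z_i$ be $Z^+$ together with the proxies of the zones $0,\dots,i$, and let $Z_{-1}=Z^+$. Condition on $X^{(i)}$ and on the proxies of the earlier zones. This determines how many proxies go into zone $i$, and into which regions. The rest of $Z^+$ is still a Poisson process, on a region that contains zone $i$. So the distance between the laws of $Z_{i-1}$ and $Z_i$ is at most the largest possible number of proxies in zone $i$ times $Cn^{-(1-27\ka)/2}$. Adding over $i$ proves the claim.
\end{proof}

The next proposition says that $\widehat Z^+$ alone reproduces the future at the origin.

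\begin{proposition}\label{propcomp}
Let $t_i+3\ell\leq t\leq\min(t_{i+1},n)$ and $|j|\leq R$. With high probability, uniformly in $i$ and $t$,
$$
V_j(\widehat Z^+,t)=\big(1+O(n^{-2\ka})\big)V_j(X,t)+O(1/n).
$$
\end{proposition}
\begin{proof}
\emph{Step 1: the points outside $Z^+$ are frozen.} Let $r=n^{1/2-\ka/5}$. For a slow point $p$, let $F_p$ be the function of Lemma \ref{leminc} at time $t_i$. It does not depend on $p$, only on the other points. By Mecke's formula for the Poisson process, the expected number of slow points with $|u_p-F_p(\la_p)|<r$ is $O(r\eta_0)=O(n^{-\ka/10})$. So we may assume that there are none.

Now $r$ exceeds both $E_1$ and $M\eta_0$ by a power of $n$. By Lemma \ref{leminc}, each slow point has the same $\om_p$ in all likely $B$ for $P^X_{t,j}$ as in the ground states of $P^X_{t_i,0}$. Together with (P1) and (P2), this shows that the numbers $\om_p$, $p\notin Z^+$, take fixed values except with probability $e^{-n^{1/5}}$. The values at the slow points add up to $k_i$. Let $Q$ be $P^X_{t,j}$ conditioned on these values.

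\emph{Step 2: the proxies are frozen.} Give each proxy the value $\om_p=\operatorname{sign}\la_p$ if it lies in one of the zones $0,\dots,i$, and $\om_p=0$ otherwise. By construction these values have the same sum as the values $\om_p$, $p\notin Z^+$, of Step 1. Combine them with the values on $Z^+$ of a ground state of $P^X_{t,j}$. We get a subset $B^*$ of $\widehat Z^+$ of the size required by $P^{\widehat Z^+}_{t,j}$.

By Lemma \ref{lemlln}, $B^*$ follows $tv$ up to $\tO(\sqrt n)$. Its field is $tv+\tO(\sqrt n)$, because it differs from the field of that ground state by $\tO(n^{2\ka})$. Thus Lemma \ref{lemstab} applies to $\widehat Z^+$. Every proxy is at distance at least $c\,\ell\eta$ from the graph of $tv$. So under $P^{\widehat Z^+}_{t,j}$ the proxies take the above values except with probability $e^{-n^{1/5}}$. Let $\widehat Q$ be this measure conditioned on those values.

\emph{Step 3: comparison.} Both $Q$ and $\widehat Q$ are measures on subsets of $Z^+$ of the same size. By \eqref{darboux}, $\widehat Q$ is obtained from $Q$ by multiplying the masses by $e^g$, where
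$$
g(\la)=2\sum_{\text{proxies}}\om_p\log|\la-\la_p|-2\sum_{p\in Y}\om_p\log|\la-\la_p| .
$$
By admissibility, $|g|\leq n^{2\ka}$ at all points of $Z^+$. Let $U$ be the set of $\la$ within $n^{-4\ka}$ of $0$ or of a central point. For $\la\notin U$, the term of a central point cancels the term of its proxy up to $O(\eta n^{4\ka})$. Every other logarithm that occurs equals $\log|\la|+O(\eta n^{4\ka})$, and the coefficients of $\log|\la|$ cancel. Hence
$$
|g(\la)|\leq Cn^{2\ka}\eta n^{4\ka}=Cn^{-6\ka},\qquad\la\notin U .
$$

Call $p\in Z^+$ \emph{active} if the logarithm of the odds of $\{\om_p\neq0\}$ under $P^X_{t,j}$ is at most $n^{3\ka}$ in absolute value. By \eqref{weight}, this logarithm is $-|u_p|$ plus a function of $\la_p$ and $X\setminus\{p\}$. The set $U$ depends only on $X_0$. By Mecke's formula, the expected number of active points is $O(n^{3\ka})$, and the expected number with $\la_p\in U$ is $\tO(n^{-\ka})$. So with high probability there are at most $n^{4\ka}$ active points, none of them over $U$, and
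$$
\sum_{p\text{ active}}|g(\la_p)|=O(n^{-2\ka}).
$$

A point that is not active is in its less probable state with $Q$-probability at most $2e^{-n^{3\ka}}$. By Lemma \ref{lemodds}, its $\widehat Q$-probability of being in that state is at most $e^{-n^{3\ka}/2}$. Condition both measures on the event that no such point is in that state. The two resulting measures have density ratio $1+O(n^{-2\ka})$, so the variances of $\sum_{p\in B}\la_p$ have ratio $1+O(n^{-2\ka})$ as well. Finally, $|\sum_{p\in B}\la_p|\leq n^6$. Hence each of the conditionings in this proof changes the variance by $o(1/n)$.
\end{proof}

\subsection{The Bernoulli property}

For two laws on words of the same length, Ornstein's distance $\bar d$ is the minimum, over all couplings, of the expected fraction of positions at which the words differ. Fix a time step $h>0$ and consider the stationary process with finitely many values
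$$
\xi(t)=\Big(\big\lfloor2^R\min(a_j(t)^2,R)\big\rfloor\Big)_{|j|\leq R},\qquad t\in h\ZZ .
$$
For $n\in h\mathbb N$, let $Q_n$ be the law of $(\xi(t))_{0<t\leq n}$.

\begin{theorem}\label{thmblock}
There are $C,\gamma>0$ such that $\bar d\,(Q_{2n},Q_n\otimes Q_n)\leq Cn^{-\gamma}$ for all $n\in h\mathbb N$.
\end{theorem}
\begin{proof}
For $0<t\leq n$, define $\widehat\xi(t)$ like $\xi(t)$, with $V_j(\widehat Z^+,t)$ in place of $a_j(t)^2$. The density of $a_j(t)^2$ is bounded near the positive multiples of $2^{-R}$. So with high probability it is not within $n^{-\ka}$ of any of those in $(0,R]$. By Propositions \ref{proprep} and \ref{propcomp}, $\widehat\xi(t)=\xi(t)$ with high probability for each $t$ covered by Proposition \ref{propcomp}. The remaining times form a fraction $O(t_0/n+\ell/M)=O(n^{-\ka/20})$.

The weights \eqref{weight} are invariant under $(\la,t)\mapsto(-\la,-t)$, and this symmetry exchanges $Z^+$ and $Z^-$. So the same construction gives a set $\widehat Z^-$, built from $Y$, $Z^-$ and independent randomness, and a process $\widehat\xi(t)$ for $-n<t\leq0$ that depends only on $\widehat Z^-$.

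Given $Y$, the sets $\widehat Z^-$ and $\widehat Z^+$ are independent. By Lemma \ref{lemtv}, their joint law is within $2n^{-1/3}$ of a product of two fixed Poisson laws. Therefore $Q_{2n}$ is within $O(n^{-\gamma})$ in $\bar d$ of a product $\nu^-\otimes\nu^+$. Taking marginals gives $\bar d\,(Q_n,\nu^\pm)=O(n^{-\gamma})$, and the triangle inequality finishes the proof.
\end{proof}

A stationary process is \emph{almost block independent} if its distance $\bar d$ to the concatenation of independent copies of its $n$-block tends to $0$ as $n\to\infty$. Shields \cite{Sh} proved that an ergodic process with finitely many values has this property if and only if it is a stationary coding of an i.i.d.\ process. We also use two theorems of Ornstein \cite{Or}. Factors of Bernoulli shifts are Bernoulli. A transformation is Bernoulli, possibly of infinite entropy, if its $\sigma$-algebra is generated by an increasing sequence of Bernoulli factors.

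\begin{theorem}\label{thmmain}
For all $\beta,\theta>0$, the Toda lattice on $\ZZ$ in thermal equilibrium is a Bernoulli flow. That is, for every $s\neq0$ the map $T_s$ is isomorphic to a Bernoulli shift.
\end{theorem}
\begin{proof}
We may assume $s>0$. Take $h=2^{-R}s$. Applying Theorem \ref{thmblock} at the scales $n,2n,4n,\dots$ we obtain, for every $k$,
\begin{equation}\label{abi}
\bar d\,\big(Q_{2^kn},Q_n^{\otimes2^k}\big)\leq\sum_{i<k}C(2^in)^{-\gamma}\leq C'n^{-\gamma}.
\end{equation}
For intermediate lengths we lose at most a factor $2$. So $\xi$ is almost block independent. It is also ergodic: by \eqref{abi} and the law of large numbers for independent blocks, the frequency of each word converges in probability to a constant. By the theorems of Shields and Ornstein, $T_h$ is Bernoulli on the $\sigma$-algebra $\mathcal A_R$ generated by $\xi$. The same is then true for its power $T_s$.

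The $\sigma$-algebras $\mathcal A_R$ increase with $R$. Together they determine $a_j(t)$ for all $j$ and for a dense set of times. Hence they determine $b_j-b_{j+1}=2\dot a_j/a_j$, and then $b_0=\lim N^{-1}\sum_{k=1}^N(b_0-b_k)$. So they generate the whole $\sigma$-algebra, and $T_s$ is Bernoulli.
\end{proof}

\begin{remark}
Ergodicity and mixing were not used as inputs; they follow from Theorem \ref{thmmain}. Adding a constant to all the momenta commutes with the flow, so the theorem also holds with nonzero mean momentum.
\end{remark}

\begin{remark}
We have not computed the entropy, which we expect to be infinite. By Ornstein's isomorphism theorem, this would make the flow isomorphic to that of the ideal gas. We also do not treat generalized Gibbs ensembles, since Lemmas \ref{lemv} and \ref{lemgamma} were obtained for the thermal state only.
\end{remark}

\section{Examples}\label{sec5}

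\subsection{The direction of motion of one particle}

Record the sign of the momentum $b_0(t)$ at the integer times. By Theorem \ref{thmmain} and Ornstein's factor theorem, this sequence is a stationary coding of an i.i.d.\ sequence, although it comes from a deterministic and integrable dynamics. In particular its canonical Markov approximations of order $r$ converge to it in $\bar d$ as $r\to\infty$ (see \cite{Or}). That is, a Markov chain with long enough memory can be coupled with the particle so as to give the wrong direction at an arbitrarily small fraction of times. This conclusion fails for every process that is not Bernoulli, even if it has the Kolmogorov property.

\subsection{The order of two neighboring particles}

The event $q_1(t)\leq q_0(t)$ is the event $a_0(t)^2\geq1$, so it is a function of $\xi(t)$ for $R=1$. Take $h=1$ and let $S_N$ be the number of integer times $1\leq t\leq N$ at which it occurs. We use \eqref{abi} with $n=\lfloor\sqrt N\rfloor$, and the variance bound for independent blocks. This gives
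$$
\EE\,\Big|\frac{S_N}N-\mathbb P(a_0^2\geq1)\Big|\leq C\big(N^{-\gamma/2}+N^{-1/4}\big)
$$
for all $\beta,\theta>0$. The exponent $\gamma$ produced by our proof is small, and we have made no attempt to optimize it.

\end{document}
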